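\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage[a4paper,left=26mm,right=26mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bh}{\mathbf h}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bet}{\boldsymbol\eta}
\newcommand{\bphi}{\boldsymbol\varphi}

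\title[Axisymmetric Navier--Stokes solutions in all dimensions]{Global regularity of axisymmetric solutions of the\\ incompressible Navier--Stokes equations\\ in all dimensions $n\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that axisymmetric solutions of the incompressible Navier--Stokes equations in $\R^n$ remain smooth for all time in every dimension $n\ge4$, for arbitrarily large data in $C_0(\R^n)$ or in $L^q(\R^n)$ with $n\le q<\infty$. The same holds for flows equivariant under a product of two orthogonal groups. The maximum principle behind the three-dimensional theorem of Ladyzhenskaya and Ukhovskii--Yudovich is not available in these classes. We replace it by the total circulation, which is monotone but only scale-invariant, and show that each doubling of the maximal velocity destroys a definite amount of it. This also yields an explicit scale-invariant velocity bound and global smooth solutions issuing from vortex filaments of any strength.
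\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the Cauchy problem in $\R^n$ ($n\ge3$) for the system
\begin{equation}\label{eq:NS}
  \partial_t\bu-\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p=\boldsymbol 0,
  \qquad \dv\bu=0,\qquad \bu(0)=\bu_0.
\end{equation}
If $\bu$ is a solution, then so is
\begin{equation}\label{eq:scaling}
  \bu_\lambda(t,\bx)=\lambda\bu(\lambda^2t,\lambda\bx),\qquad\lambda>0.
\end{equation}
This transformation multiplies the kinetic energy by $\lambda^{2-n}$, so the energy says less and less about small scales as the dimension grows. Data in $L^q$ with $n\le q\le\infty$ generate smooth solutions for a short time \cite{Giga1986,GIM1999,Kato1984}, and data that are small in a scale-invariant norm generate global ones \cite{Kato1984,KochTataru2001}.

For data of arbitrary size, regularity theory in high dimensions has mainly concerned problems without genuine time dependence. Regular stationary solutions were obtained by Frehse and R\r u\v zi\v cka \cite{FR1994}, Struwe \cite{Struwe1995}, Li and Yang \cite{LiYang2022}, and Wang and Yang \cite{WangYang2026}. Lai, Zhang, and Zheng \cite{LZZ2026} recently extended the forward self-similar solutions of Jia and \v Sver\'ak \cite{JiaSverak2014} to every $n\ge5$. These high-dimensional results rest on a maximum principle for a Bernoulli function, which is spoiled in the Cauchy problem by the term $\partial_tp$. Some restriction on the flow is to be expected there. Already for $n=3$, blow-up with a smooth force has been reported \cite{LeiRen2026,OpenAI2026}, and blow-up without force has been announced by Alp\"oge and Buckmaster (see the account in \cite{George2026}).

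The classical large-data regularity theorem in the presence of vortex stretching is due to Ladyzhenskaya \cite{Lady1968} and Ukhovskii and Yudovich \cite{UY1968}: three-dimensional axisymmetric flows without swirl stay smooth. See \cite{LMNP1999} for a short proof, and Feng and \v Sver\'ak \cite{FengSverak2015} and Gallay and \v Sver\'ak \cite{GallaySverak2015} for data of critical regularity. The mechanism depends on a coincidence. For such a flow in $\R^n$, with cylindrical coordinates $(r,z)$ and scalar vorticity $\omega$, one has
\begin{equation}\label{eq:omegar}
  \Bigl(\partial_t+\bu\cdot\nabla-\partial_r^2-\frac nr\partial_r-\partial_z^2\Bigr)\frac\omega r
  =(n-3)\,\frac{u_r}r\,\frac\omega r .
\end{equation}
The right-hand side vanishes when $n=3$, and the maximum principle then gives a subcritical bound. For $n\ge4$ the stretching term can be removed by passing to $\omega/r^{n-2}$, but this produces an inverse-square potential of the unfavorable sign:
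\begin{equation}\label{eq:omegark}
  \Bigl(\partial_t+\bu\cdot\nabla-\partial_r^2-\frac{3(n-2)}r\partial_r-\partial_z^2\Bigr)\frac\omega{r^{n-2}}
  =\frac{2(n-2)(n-3)}{r^2}\,\frac\omega{r^{n-2}} .
\end{equation}
Moreover, $\omega/r^{n-2}$ is in general unbounded even for Schwartz data. In this respect smooth flows in high dimensions resemble the $C^{1,\alpha}$ flows in $\R^3$ for which Elgindi \cite{Elgindi2021} proved inviscid blow-up. Drivas and Elgindi \cite{DrivasElgindi2023} accordingly asked whether smooth axisymmetric Euler flows can become singular when $n\ge4$; see \cite{CJL2022,GMT2023,MillerTsai2022} for regularity criteria and for lower bounds on vortex stretching. We show that with viscosity no singularity occurs, in any dimension. To our knowledge this was not previously known for any $n\ge4$.

We treat a somewhat larger family of symmetries. Fix integers $k_1\ge1$ and $k_2\ge0$ with $k_1+k_2=n-2$, write $\bx=(\bx',\bx'')\in\R^{k_1+1}\times\R^{k_2+1}$, and set
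\[
  \mathcal G:=
  \begin{cases}
    O(n-1),\ \text{acting on }\bx', & k_2=0,\\
    O(k_1+1)\times O(k_2+1), & k_2\ge1.
  \end{cases}
\]
A vector field is called \emph{symmetric} if $\bu(Q\bx)=Q\bu(\bx)$ for all $Q\in\mathcal G$. The case $k_2=0$ is the axisymmetric one. For $n\ge4$, equivariance under the rotations $SO(n-1)$ already implies equivariance under $O(n-1)$, so no separate hypothesis on swirl is being made. Let $C_0(\R^n)$ be the space of continuous fields tending to zero at infinity. Mild solutions are recalled in Appendix~\ref{app:mild}.

\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $X$ be either $C_0(\R^n)$ or $L^q(\R^n)$ with $n\le q<\infty$. For every symmetric divergence-free $\bu_0\in X$, the mild solution of \eqref{eq:NS} is global:
\[
  \bu\in C([0,\infty);X)\cap C^\infty((0,\infty)\times\R^n),
\]
and $\bu$ and all of its spatial derivatives are bounded on $[s,t]\times\R^n$ whenever $0<s<t<\infty$.
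\end{theorem}

A symmetric field is determined by its restriction to the meridional plane $\{\xi_1\mathbf e_1+\xi_2\mathbf e_n\}$, to which it is tangent. We denote this restriction by $\bv_{\bu}=(v_1,v_2)$ and its curl by $\omega_{\bu}:=\partial_1v_2-\partial_2v_1$. The orbits of $\mathcal G$ of maximal dimension are parametrized by
\[
  D:=\{\bxi\in\R^2\mid \xi_i>0\text{ for all }i\in I\},\qquad I:=\{i\mid k_i\ge1\},
\]
which is a half-plane or a quadrant. The \emph{total circulation} of $\bu$ is $\|\omega_{\bu}\|_{L^1(D)}$, taken with respect to the planar measure $\mathrm d\bxi$. It is invariant under \eqref{eq:scaling}, and it is finite for Schwartz fields.

\begin{theorem}\label{thm:bound}
Let $n\ge3$. There is a constant $C=C(n)$ such that the following holds for every $\Lambda\ge1$, with $\mathcal M(\Lambda):=\exp\exp(C\Lambda^{22})$.
\begin{enumerate}
\item[\textup{(i)}]
Let $\bu_0\in C_0(\R^n)$ be symmetric, divergence-free, and smooth with bounded derivatives of all orders. If $\|\omega_{\bu_0}\|_{L^1(D)}\le\Lambda$, then the mild solution is global and
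\begin{equation}\label{eq:typeI}
  \|\omega_{\bu}(t)\|_{L^1(D)}\le\Lambda,
  \qquad
  \|\bu(t)\|_\infty\le\frac{\mathcal M(\Lambda)}{\sqrt t},
  \qquad t>0.
\end{equation}

\item[\textup{(ii)}]
Let $\omega_0$ be a signed Borel measure on $D$ of total variation at most $\Lambda$, and let $\bu_0\in L^1_{\mathrm{loc}}(\R^n)$ be its Biot--Savart velocity \eqref{eq:BS}. Then \eqref{eq:NS} has a symmetric solution $\bu\in C^\infty((0,\infty)\times\R^n)$ which is mild on $[s,\infty)$ for every $s>0$, satisfies \eqref{eq:typeI}, and tends to $\bu_0$ in $\mathscr D'(\R^n)$ as $t\downarrow0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:main}
(1) No sign condition on the vorticity and no vanishing condition on the axis is imposed, and Theorem~\ref{thm:main} allows infinite energy and infinite circulation. In particular it applies to the truncations of symmetric $(-1)$-homogeneous data whose short-time evolution serves as the background flow in \cite{LZZ2026}. It also excludes, among symmetric mild solutions, backward self-similar and discretely self-similar blow-up with a profile in $C_0$.

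(2) A Dirac mass $\omega_0$ in Theorem~\ref{thm:bound}(ii) is a vortex filament of codimension two, supported on a sphere or on a product of two spheres. For $n=3$ this is the vortex ring treated in \cite{FengSverak2015}.

(3) Every symmetric divergence-free Schwartz field has a neighborhood in $L^n(\R^n)$ in which all divergence-free data, symmetric or not, generate global smooth solutions. Indeed, \eqref{eq:typeI} and the energy inequality give $\|\bu(t)\|_n\to0$ as $t\to\infty$. One then combines continuous dependence on a compact time interval with the small-data theorem of \cite{Kato1984}.

(4) The method needs a two-dimensional orbit space and the absence of swirl. It does not settle the regularity question for general flows or for three-dimensional flows with swirl. Nor does it answer the question raised in \cite{LZZ2026} of whether all weak self-similar profiles obeying the energy inequality are smooth. We have not tried to optimize $\mathcal M(\Lambda)$.
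\end{remark}

Let us describe the argument. In the meridional plane the vorticity solves a Fokker--Planck equation with absorption on $\partial D$, so the total circulation cannot increase. For $n=3$ this is in \cite{GallaySverak2015}, as is the planar bound
\begin{equation}\label{eq:introBS}
  \|\bu\|_\infty^2\le C\|\omega_{\bu}\|_{L^\infty(D)}\|\omega_{\bu}\|_{L^1(D)} .
\end{equation}
Both facts survive in all dimensions. A large scale-invariant bound does not by itself prevent concentration, however. What we use is that the circulation can be \emph{spent} only once.

Consider a time at which $\|\bu\|_\infty$ reaches a new record, and rescale so that the record equals one. By \eqref{eq:introBS}, there is a disc of definite size in $D$ that carries a definite amount of vorticity. Far from $\partial D$ the meridional drift is nearly divergence-free, and Nash's argument \cite{Nash1958} forces the vorticity to be small there. The disc therefore lies within a bounded distance of $\partial D$. This alternative between a planar regime and an axial regime goes back to Koch, Nadirashvili, Seregin, and \v Sver\'ak \cite{KNSS2009}.

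Next, the velocity remains bounded for a definite time after the record. During that time a fixed fraction of the disc's vorticity must be destroyed, either on $\partial D$ or by cancellation. We quantify this with an exponential barrier for the adjoint operator. For $n=3$ the adjoint has the form of the swirl equation, and the absorbing effect of the axis in that equation underlies the exclusion of Type~I singularities in \cite{CSTY2009,KNSS2009,LeiZhang2011}. Here the effect acts on the very quantity that controls the drift, so no Type~I assumption is needed. Successive doublings of the velocity are charged to disjoint time intervals, and their number is therefore bounded. Counting scales against a critical bound is in the spirit of \cite{Tao2021}.

Finally, data of infinite circulation are split, as in Calder\'on \cite{Calderon1990}, into a compactly supported part and a part that is small in $L^\infty$. The interaction of the two parts adds only a finite amount of circulation in finite time.

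Section~\ref{sec:reduction} derives the meridional equation and the Biot--Savart estimates. Section~\ref{sec:loss} proves the lower bound for the loss of circulation. Both theorems are proved in Section~\ref{sec:proofs}. The facts about mild solutions that we use are gathered in Appendix~\ref{app:mild}.

\subsection*{Notation}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^n)$; norms over $D$ always display the domain. The space $C_b^\infty$ consists of smooth fields that are bounded together with all their derivatives. We set
\[
  d(\bxi):=\operatorname{dist}(\bxi,\partial D)=\min_{i\in I}\xi_i,
  \qquad
  \bb(\bxi):=\Bigl(\frac{k_1}{\xi_1},\frac{k_2}{\xi_2}\Bigr),
  \qquad
  \langle\cdot\rangle:=(1+|\cdot|^2)^{1/2},
\]
where the second component of $\bb$ is zero if $k_2=0$. Applied to functions of $\bxi$, the operators $\nabla$, $\dv$, and $\Delta$ are the planar ones, and $B_\rho(\bxi)$ is a disc. For fields on $\R^n$ we use $(\Omega_{\bu})_{ij}=\partial_ju_i-\partial_iu_j$ and $(\dv\mathbf F)_i=\sum_j\partial_jF_{ij}$. Unless stated otherwise, the positive constants $c$ and $C$ depend only on $n$.

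\section{Meridional equation and Biot--Savart estimates}\label{sec:reduction}

Define $\bxi(\bx):=(|\bx'|,|\bx''|)$ if $k_2\ge1$, and $\bxi(\bx):=(|\bx'|,x_n)$ if $k_2=0$. Where $\bxi(\bx)\in D$, the vectors $\mathbf n_i:=\nabla_{\bx}\xi_i$ are orthonormal, and a smooth symmetric field takes the form
\begin{equation}\label{eq:form}
  \bu=v_1\mathbf n_1+v_2\mathbf n_2,
  \qquad
  \Omega_{\bu}=\omega_{\bu}\,\mathbf J,
  \qquad
  \mathbf J:=\mathbf n_2\otimes\mathbf n_1-\mathbf n_1\otimes\mathbf n_2 .
\end{equation}
The function $\omega_{\bu}$ is smooth on the whole meridional plane and is odd in $\xi_i$ for each $i\in I$. Hence
\begin{equation}\label{eq:vanish}
  |\omega_{\bu}(\bxi)|\le d(\bxi)\,\|\nabla\omega_{\bu}\|_{L^\infty(D)},\qquad\bxi\in D.
\end{equation}

\begin{lemma}\label{lem:equation}
Let $\bu$ be smooth, symmetric, and divergence-free, and write $\bv=\bv_{\bu}$ and $\omega=\omega_{\bu}$. Then
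\begin{equation}\label{eq:div}
  \dv\bv=-\bb\cdot\bv\quad\text{in }D.
\end{equation}
If in addition $\bu$ solves \eqref{eq:NS}, then
\begin{equation}\label{eq:vort}
  \partial_t\omega+\dv\bigl((\bv-\bb)\,\omega\bigr)-\Delta\omega=0\quad\text{in }D.
\end{equation}
\end{lemma}

\begin{proof}
Since $\dv_{\bx}\mathbf n_i=b_i$, identity \eqref{eq:div} follows from \eqref{eq:form}. The meridional components of $\Delta_{\bx}\bu$ are $\Delta v_i+\bb\cdot\nabla v_i+(\partial_ib_i)v_i$ for $i=1,2$. Subtracting $\partial_i(\dv\bv+\bb\cdot\bv)=0$ turns them into
\[
  \bigl(-\partial_2\omega-b_2\omega,\ \partial_1\omega+b_1\omega\bigr),
\]
whose curl is $\Delta\omega+\dv(\bb\,\omega)$. As $\bu$ is tangent to the meridional plane, the convective term restricts to $(\bv\cdot\nabla)\bv$, whose curl is $\dv(\bv\,\omega)$. The pressure gradient restricts to a gradient. This proves \eqref{eq:vort}.
\end{proof}

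For $\bxi\in D$, let $\mathcal O_{\bxi}:=\{\bx\mid\bxi(\bx)=\bxi\}$ be the corresponding orbit, and let $\sigma_{\bxi}$ be its $(n-2)$-dimensional surface measure. Then $\mathrm d\bx=\mathrm d\sigma_{\bxi}\dd\bxi$. Since $\mathcal O_{\bxi}$ is a sphere or a product of two spheres, every ball $B\subset\R^n$ of radius $\rho$ satisfies
\begin{equation}\label{eq:area}
  \sigma_{\bxi}(B)\le C\prod_{i\in I}\min\{\rho,\xi_i\}^{k_i}
  \le C\rho^{n-2}\prod_{i\in I}\min\Bigl\{1,\frac{\xi_i}\rho\Bigr\}.
\end{equation}
A point $\bx\in\mathcal O_{\bet}$ lies at distance $|\bxi-\bet|$ from $\mathcal O_{\bxi}$. Summing \eqref{eq:area} over the radii $\rho=2^l|\bxi-\bet|$ with $l\ge1$, we obtain
\begin{equation}\label{eq:kernel}
  \int_{\mathcal O_{\bxi}}\frac{\mathrm d\sigma_{\bxi}(\by)}{|\bx-\by|^{n-1}}\le C\,P(\bet,\bxi),
  \qquad
  P(\bet,\bxi):=\frac1{|\bxi-\bet|}\prod_{i\in I}\min\Bigl\{1,\frac{\xi_i}{|\bxi-\bet|}\Bigr\}.
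\end{equation}
Thus, in every dimension, the kernel is dominated by the planar one.

\begin{lemma}\label{lem:BS}
Let $\bh\in C_0(\R^n)\cap C_b^\infty$ be symmetric and divergence-free. Suppose that $\zeta:=\omega_{\bh}$ satisfies $\Gamma:=\|\zeta\|_{L^1(D)}<\infty$. Then
\begin{align}
  \|\bh\|_\infty^2&\le C\,\Gamma\,\|\zeta\|_{L^\infty(D)},\label{eq:BSsup}\\
  \|\bv_{\bh}\|_{L^1(D)}&\le C\,\Gamma+C\|\bh\|_1,\label{eq:BSL1}\\
  \sup_{\bx_0\in\R^n}\int_{|\bx-\bx_0|<1}|\bh|\dd\bx&\le C\,\Gamma.\label{eq:BSloc}
\end{align}
\end{lemma}

\begin{proof}
We have $\Delta\bh=\dv\Omega_{\bh}$. Apply Green's formula at the center $\bx$ of a ball of radius $\ell$ and integrate by parts once. The spherical mean of $\bh$ tends to zero as $\ell\to\infty$, which leaves
\[
  |\bh(\bx)|\le C\int_{\R^n}\frac{|\Omega_{\bh}(\by)|}{|\bx-\by|^{n-1}}\dd\by .
\]
By \eqref{eq:form} and \eqref{eq:kernel}, this gives
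\begin{equation}\label{eq:pointwise}
  |\bv_{\bh}(\bet)|\le C\int_DP(\bet,\bxi)\,|\zeta(\bxi)|\dd\bxi,\qquad\bet\in D.
\end{equation}
Splitting the integral at $|\bxi-\bet|=\rho$ bounds it by $C(\rho\|\zeta\|_{L^\infty(D)}+\Gamma/\rho)$. Optimizing in $\rho$ yields \eqref{eq:BSsup}. By \eqref{eq:area}, the integral in \eqref{eq:BSloc} is at most $C\int_{D\cap B_1(\bxi(\bx_0))}|\bv_{\bh}|\dd\bet$, and this is at most $C\Gamma$ by \eqref{eq:pointwise}.

We turn to \eqref{eq:BSL1}. Orbits with $d(\bet)\ge1$ have area at least $c$, so this part of $D$ contributes at most $C\|\bh\|_1$. The rest is covered by the strips $S_i:=\{\bet\in D\mid\eta_i<1\}$, $i\in I$. By \eqref{eq:pointwise} it suffices to prove
\begin{equation}\label{eq:strip}
  \sup_{\bxi\in D}\int_{S_i}P(\bet,\bxi)\dd\bet\le C.
\end{equation}
Put $\rho:=\max\{1,\xi_i\}$. A disc of radius $\ell$ meets $S_i$ in a set of area at most $2\ell$. The region $|\bet-\bxi|\ge\rho$ therefore contributes at most
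\[
  \sum_{l\ge0}\frac{\rho}{(2^l\rho)^2}\,2^{l+2}\rho=8 .
\]
If $\xi_i\le2$, the region $|\bet-\bxi|<\rho$ contributes at most $4\pi$. If $\xi_i>2$, then $|\bet-\bxi|\ge\rho/2$ on $S_i$, and that region contributes at most $4$. This proves \eqref{eq:strip}.
\end{proof}

Let $E$ be the fundamental solution of $-\Delta$ in $\R^n$. The Biot--Savart velocity of a finite signed measure $\omega_0$ on $D$ is
\begin{equation}\label{eq:BS}
  \mathcal B[\omega_0](\bx):=-\int_D\int_{\mathcal O_{\bxi}}\mathbf J(\by)\,\nabla E(\bx-\by)\dd\sigma_{\bxi}(\by)\,\omega_0(\mathrm d\bxi).
\end{equation}
The proof of \eqref{eq:BSloc} shows that the integral converges absolutely for almost every $\bx$ and that $\mathcal B[\omega_0]\in L^1_{\mathrm{loc}}(\R^n)$. If $\omega_0\in C_c^\infty(D)$, then $\omega_0\,\mathrm d\xi_1\wedge\mathrm d\xi_2$ is a smooth, closed, compactly supported two-form on $\R^n$. In that case $\mathcal B[\omega_0]$ is a symmetric divergence-free field in $C_0\cap C_b^\infty$ whose scalar vorticity is $\omega_0$.

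\section{Loss of circulation}\label{sec:loss}

To handle data of infinite circulation later, we allow a source term in \eqref{eq:vort}. We call a pair $(\bu,\bh)$ \emph{admissible} on $[t_0,t_1]$ if the following conditions hold.
\begin{itemize}
\item The fields $\bu$ and $\bh$ are smooth, symmetric, and divergence-free. They are bounded on $[t_0,t_1]\times\R^n$ together with all spatial derivatives, and $\bh(t)\in C_0(\R^n)$ for each $t$.
\item With $\bv:=\bv_{\bu}$ and $\zeta:=\omega_{\bh}$, we have $\zeta(t_0)\in L^1(D)$ and
\begin{equation}\label{eq:source}
  f:=\partial_t\zeta+\dv\bigl((\bv-\bb)\,\zeta\bigr)-\Delta\zeta\in L^1((t_0,t_1)\times D).
\end{equation}
\end{itemize}
The basic example is a solution $\bu$ of \eqref{eq:NS} with $\bh=\bu$ and $f=0$. For an admissible pair we set
\begin{equation}\label{eq:lossdef}
  \Gamma(t):=\|\zeta(t)\|_{L^1(D)},
  \qquad
  \mathcal L(s,t):=\Gamma(s)-\Gamma(t)+\int_s^t\|f(\tau)\|_{L^1(D)}\dd\tau .
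\end{equation}
Thus $\mathcal L(s,t)$ is the circulation destroyed between the times $s$ and $t$. Admissibility is preserved when \eqref{eq:scaling} is applied to both fields. Each term in \eqref{eq:lossdef} is then unchanged, apart from the rescaling of time.

\subsection{Absorption near the boundary}\label{subsec:absorption}

\begin{lemma}\label{lem:absorption}
Let $(\bu,\bh)$ be admissible on $[t_0,t_1]$. Then $\Gamma$ is bounded and $\mathcal L(s,t)\ge0$ for $t_0\le s\le t\le t_1$. Moreover, for every $K>0$ with $K\ge2\sup|\bu|$,
\begin{equation}\label{eq:absorption}
  \int_De^{-Kd(\bxi)}|\zeta(s,\bxi)|\dd\bxi\le\mathcal L(s,t)+e^{-K^2(t-s)/2}\,\Gamma(t).
\end{equation}
\end{lemma}

\begin{proof}
\noindent\emph{Step 1.}
Let $\mathcal A:=\Delta+(\bv-\bb)\cdot\nabla$ and $\phi_K(\bxi):=\prod_{i\in I}(1-e^{-K\xi_i})$. We claim that
\begin{equation}\label{eq:barrier}
  \mathcal A\phi_K\le-\frac{K^2}2(1-\phi_K)\quad\text{in }D.
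\end{equation}
For $i\in I$ we have $\partial_i\phi_K\ge0$ and $\partial_i^2\phi_K=-K\partial_i\phi_K$. Since $|\bv|\le K/2$ and $k_i\ge1$,
\begin{equation}\label{eq:barrier1}
  \mathcal A\phi_K\le-\sum_{i\in I}\Bigl(\frac K2+\frac1{\xi_i}\Bigr)\partial_i\phi_K .
\end{equation}
If $I=\{1\}$, then $\partial_1\phi_K=K(1-\phi_K)$ and \eqref{eq:barrier} follows. If $I=\{1,2\}$, put $\alpha=K\xi_1$ and $\beta=K\xi_2$. Then
\[
  \partial_1\phi_K+\partial_2\phi_K=K\bigl(1-\phi_K-e^{-\alpha-\beta}\bigr).
\]
The elementary inequality $1-e^{-\alpha}\ge\alpha e^{-\alpha}$ and its analogue for $\beta$ give
\[
  \frac{\partial_1\phi_K}{\xi_1}+\frac{\partial_2\phi_K}{\xi_2}
  \ge K^2e^{-\alpha-\beta}\Bigl(\frac\beta\alpha+\frac\alpha\beta\Bigr)\ge2K^2e^{-\alpha-\beta}.
\]
Inserting both relations into \eqref{eq:barrier1} proves \eqref{eq:barrier}.

\smallskip
\noindent\emph{Step 2.}
The coefficients of \eqref{eq:source} are smooth in $D$, so Kato's inequality gives
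\begin{equation}\label{eq:Kato}
  \partial_t|\zeta|+\dv\bigl((\bv-\bb)|\zeta|\bigr)-\Delta|\zeta|\le|f|
  \quad\text{in }\mathscr D'((t_0,t_1)\times D).
\end{equation}
For $0<\varepsilon\le1$ let $\rho_\varepsilon:=e^{-\varepsilon\langle\bxi\rangle}$. Because $\bb\cdot\bxi=n-2$, we have $|\mathcal A\rho_\varepsilon|\le C(1+K)\varepsilon\rho_\varepsilon$. Also $\nabla\phi_K\cdot\nabla\rho_\varepsilon\le0$ in $D$. Hence \eqref{eq:barrier} implies
\begin{equation}\label{eq:barrier2}
  \mathcal A(\phi_K\rho_\varepsilon)\le-\frac{K^2}2(1-\phi_K)\rho_\varepsilon+C(1+K)\varepsilon\,\phi_K\rho_\varepsilon .
\end{equation}

The function $\phi_K\rho_\varepsilon$ may be used as a test function in \eqref{eq:Kato}. At infinity this is justified by its exponential decay and by the boundedness of $\zeta$ and $\bb\,\zeta$; see \eqref{eq:vanish}. Near $\partial D$, insert cutoffs $\theta(\xi_i/\kappa)$ for $i\in I$, where $\theta$ vanishes on $[0,1]$ and equals one on $[2,\infty)$. On $\{\kappa\le\xi_i\le2\kappa\}$, both $\zeta$ and $\phi_K$ are $O(\kappa)$. Every integrand in which a derivative falls on a cutoff is therefore $O(\rho_\varepsilon)$ on a strip of width $\kappa$, and its integral vanishes as $\kappa\downarrow0$. Using \eqref{eq:barrier2}, we obtain for $s\le t$
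\begin{align*}
  &\int_D\phi_K\rho_\varepsilon|\zeta(t)|\dd\bxi
   +\frac{K^2}2\int_s^t\!\!\int_D(1-\phi_K)\rho_\varepsilon|\zeta|\dd\bxi\dd\tau\\
  &\qquad\le\int_D\phi_K\rho_\varepsilon|\zeta(s)|\dd\bxi
   +\int_s^t\!\!\int_D\bigl(|f|+C(1+K)\varepsilon\,\phi_K\rho_\varepsilon|\zeta|\bigr)\dd\bxi\dd\tau .
\end{align*}
With $s=t_0$, Gr\"onwall's inequality bounds the left-hand side uniformly in $t$ and $\varepsilon$. We may thus let $\varepsilon\downarrow0$. In terms of $N_K(t):=\int_D\phi_K|\zeta(t)|\dd\bxi$, the result is
\begin{equation}\label{eq:NK}
  N_K(t)+\frac{K^2}2\int_s^t(\Gamma-N_K)\dd\tau\le N_K(s)+\int_s^t\|f\|_{L^1(D)}\dd\tau .
\end{equation}
Drop the nonnegative second term and let $K\to\infty$. By monotone convergence, $\Gamma(t)\le\Gamma(s)+\int_s^t\|f\|_{L^1(D)}\dd\tau$. Thus $\Gamma$ is bounded and $\mathcal L\ge0$.

\smallskip
\noindent\emph{Step 3.}
Fix $s\le t$ and $K$. For $\tau\in[s,t]$ define
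\[
  y(\tau):=\Gamma(t)-N_K(\tau)-\int_\tau^t\|f\|_{L^1(D)}\dd\tau'
  =\Gamma(\tau)-N_K(\tau)-\mathcal L(\tau,t).
\]
Since $\mathcal L\ge0$, we have $y\le\Gamma-N_K$. Inequality \eqref{eq:NK} on $[s,\tau]$ therefore gives
\[
  y(\tau)\ge y(s)+\frac{K^2}2\int_s^\tau y(\tau')\dd\tau' .
\]
By Gr\"onwall's inequality, $y(s)\le e^{-K^2(t-s)/2}y(t)\le e^{-K^2(t-s)/2}\Gamma(t)$. On the other hand,
\[
  y(s)=\int_D(1-\phi_K)|\zeta(s)|\dd\bxi-\mathcal L(s,t),
\]
and $1-\phi_K\ge e^{-Kd}$. This proves \eqref{eq:absorption}.
\end{proof}

\subsection{Planar decay and the cost of a velocity record}\label{subsec:cost}

Let $\tau_0\in(0,1)$ be the constant in Lemma~\ref{lem:mild}. By part (ii) of that lemma, we can fix $C_0=C_0(n)\ge1$ with the following property: every symmetric mild solution with $|\bu|\le2$ on $[t-1,t]\times\R^n$ satisfies
\begin{equation}\label{eq:C0}
  |\omega_{\bu}(t)|+|\nabla\omega_{\bu}(t)|\le C_0-1\quad\text{in }D.
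\end{equation}
In this subsection we consider admissible pairs for which, at all times of the interval in question,
\begin{equation}\label{eq:normalized}
  |\bu|\le2,\qquad|\zeta|+|\nabla\zeta|\le C_0,\qquad\Gamma\le\Lambda .
\end{equation}

\begin{lemma}\label{lem:Nash}
Let $\Lambda\ge1$ and $T>0$, and let $(\bu,\bh)$ be admissible on $[-T,0]$ and satisfy \eqref{eq:normalized}. If $d(\bxi_0)\ge R\ge4$, then
\begin{equation}\label{eq:Nash}
  \int_{B_1(\bxi_0)}\zeta(0,\bxi)^2\dd\bxi
  \le C\Bigl(\frac{\Lambda^2}T+\frac{\Lambda^{3/2}}{R^{1/2}}+\int_{-T}^0\|f\|_{L^1(D)}\dd t\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_{R/2}(\bxi_0))$ with $0\le\chi\le1$, $\chi=1$ on $B_{R/4}(\bxi_0)$, and $|\nabla\chi|\le C/R$. Set $\mathbf V:=\bv-\bb$ and $Y(t):=\int\chi^2\zeta^2\dd\bxi$. Multiplying \eqref{eq:source} by $\chi^2\zeta$ gives
\[
  \frac12Y'+\int|\nabla(\chi\zeta)|^2\dd\bxi
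  =\int\Bigl(|\nabla\chi|^2+\chi\mathbf V\cdot\nabla\chi-\frac12\chi^2\dv\mathbf V\Bigr)\zeta^2\dd\bxi
   +\int\chi^2\zeta f\dd\bxi .
\]
On the support of $\chi$ we have $d\ge R/2$. Hence $|\mathbf V|\le C$ there, and \eqref{eq:div} gives
\[
  |\dv\mathbf V|=\Bigl|-\bb\cdot\bv+\sum_{i\in I}\frac{k_i}{\xi_i^2}\Bigr|\le\frac CR .
\]
Furthermore, $\int_D\zeta^2\dd\bxi\le C_0\Lambda$ by \eqref{eq:normalized}. Nash's inequality in the plane \cite{Nash1958} states that $\|g\|_{L^2}^4\le C\|g\|_{L^1}^2\|\nabla g\|_{L^2}^2$. Applying it to $g=\chi\zeta$, we find constants $c_2,C_2>0$ with
\[
  Y'\le-\frac{c_2}{\Lambda^2}\,(Y^2-Y_*^2)+C_2\|f\|_{L^1(D)},
  \qquad
  Y_*:=\Bigl(\frac{C_2\Lambda^3}{c_2R}\Bigr)^{1/2}.
\]
Let $Z(t):=Y(t)-Y_*-C_2\int_{-T}^t\|f\|_{L^1(D)}\dd\tau$. Wherever $Z>0$, we have $Y\ge Z+Y_*$, and so $Z'\le-c_2\Lambda^{-2}Z^2$. If $Z(0)>0$, it follows that $Z>0$ throughout $[-T,0]$, and integration gives $Z(0)\le\Lambda^2/(c_2T)$. This bound is trivial if $Z(0)\le0$. In both cases \eqref{eq:Nash} follows.
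\end{proof}

The next proposition combines the two lemmas and is the main step of the paper.

\begin{proposition}\label{prop:cost}
There is a constant $C_1=C_1(n)\ge4$ with the following property. Given $\Lambda\ge1$, set
\begin{equation}\label{eq:parameters}
  T:=C_1\Lambda^6,\qquad R:=C_1\Lambda^{11},\qquad\delta:=\exp\bigl(-18R^2/\tau_0\bigr).
\end{equation}
Let $(\bu,\bh)$ be admissible on $[-T,\tau_0]$, and assume \eqref{eq:normalized} together with
\begin{equation}\label{eq:record}
  \|\bh(0)\|_\infty\ge\frac12,\qquad\int_{-T}^0\|f\|_{L^1(D)}\dd t\le\delta .
\end{equation}
Then $\mathcal L(0,\tau_0)\ge\delta$.
\end{proposition}

\begin{proof}
The constants $c$, $C$, $c_3$, and $c_4$ in this proof do not depend on $C_1$.

\smallskip
\noindent\emph{Step 1.}
By \eqref{eq:BSsup} and \eqref{eq:record}, there are $c_3=c_3(n)\in(0,1)$ and $\bxi_0\in D$ such that $|\zeta(0,\bxi_0)|\ge2c_3/\Lambda$. Let $B$ be the disc of radius $c_3/(C_0\Lambda)\le1$ centered at $\bxi_0$. By \eqref{eq:vanish} and \eqref{eq:normalized}, this disc lies in $D$, and $|\zeta(0)|\ge c_3/\Lambda$ on it. Consequently, for some $c_4=c_4(n)>0$,
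\begin{equation}\label{eq:blob}
  \int_B|\zeta(0)|\dd\bxi\ge\frac{c_4}{\Lambda^3},
  \qquad
  \int_B\zeta(0)^2\dd\bxi\ge\frac{c_4}{\Lambda^4}.
\end{equation}

\smallskip
\noindent\emph{Step 2.}
Suppose that $d(\bxi_0)\ge R$. Since $\delta\le1/R$, Lemma~\ref{lem:Nash} and \eqref{eq:parameters} give
\[
  \frac{c_4}{\Lambda^4}\le\frac C{\Lambda^4}\Bigl(\frac2{C_1}+\frac1{\sqrt{C_1}}\Bigr),
\]
which is false for large $C_1$. Hence $d(\bxi_0)<R$, and $d\le2R$ on $B$.

\smallskip
\noindent\emph{Step 3.}
Apply Lemma~\ref{lem:absorption} with $s=0$, $t=\tau_0$, and $K:=6R/\tau_0\ge4$. For this choice, $K^2\tau_0/2=3KR$ and $\delta=e^{-3KR}$. By \eqref{eq:absorption} and \eqref{eq:blob},
\[
  \mathcal L(0,\tau_0)\ge\frac{c_4}{\Lambda^3}e^{-2KR}-\Lambda e^{-3KR}
  =\Bigl(\frac{c_4\,e^{KR}}{\Lambda^3}-\Lambda\Bigr)\delta .
\]
As $e^{KR}\ge R=C_1\Lambda^{11}$, the bracket is at least one provided that $C_1\ge2/c_4$.
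\end{proof}

\section{Global bounds and proofs of the main theorems}\label{sec:proofs}

\subsection{Data of finite circulation}\label{subsec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
\noindent\emph{Part (i).}
Let $[0,T_*)$ be the maximal interval of existence. By Lemmas~\ref{lem:mild} and~\ref{lem:equation}, the pair $(\bu,\bu)$ is admissible with $f=0$ on $[0,t]$ for every $t<T_*$. Lemma~\ref{lem:absorption} shows that $\Gamma(t)=\|\omega_{\bu}(t)\|_{L^1(D)}$ is nonincreasing. In particular $\Gamma\le\Lambda$.

Let $T$ and $\delta$ be as in \eqref{eq:parameters}, and put
\[
  m(t):=\sqrt t\,\|\bu(t)\|_\infty,
  \qquad
  m_j:=2^j\sqrt{2(T+1)}\quad(j\ge0).
\]
The function $m$ is continuous and $m(0)=0$. Suppose that it reaches the value $m_j$. Let $t_j$ be the first time at which it does, and set $M_j:=\|\bu(t_j)\|_\infty=m_j/\sqrt{t_j}$.

Since $(T+1)M_j^{-2}\le t_j/2$, and $m\le m_j$ before $t_j$, we have
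\[
  \|\bu(t)\|_\infty\le\sqrt2\,M_j
  \quad\text{for }t_j-(T+1)M_j^{-2}\le t\le t_j .
\]
By Lemma~\ref{lem:mild}(i), the time $t_j':=t_j+\tau_0M_j^{-2}$ is smaller than $T_*$, and $\|\bu(t)\|_\infty\le\frac54M_j$ on $[t_j,t_j']$. As $t_j'\le\frac32t_j$, it follows that
\begin{equation}\label{eq:disjoint}
  m(t)\le\frac54\sqrt{\frac32}\;m_j<m_{j+1}\quad\text{for }0\le t\le t_j' .
\end{equation}

The rescaled solution
\begin{equation}\label{eq:rescaled}
  \bu_j(t,\bx):=\frac1{M_j}\,\bu\Bigl(t_j+\frac t{M_j^2},\,\frac{\bx}{M_j}\Bigr)
\end{equation}
is symmetric, is bounded by $2$ on $[-T-1,\tau_0]\times\R^n$, and has $\|\bu_j(0)\|_\infty=1$. In view of \eqref{eq:C0}, Proposition~\ref{prop:cost} applies to $(\bu_j,\bu_j)$. In the original variables its conclusion reads
\[
  \Gamma(t_j)-\Gamma(t_j')\ge\delta .
\]
By \eqref{eq:disjoint}, the intervals $[t_j,t_j']$ are pairwise disjoint. Since $\Gamma$ is nonincreasing and nonnegative, at most $\Lambda/\delta$ of the levels $m_j$ are reached. Therefore
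\[
  \sup_{0<t<T_*}\sqrt t\,\|\bu(t)\|_\infty\le2^{\Lambda/\delta}\sqrt{2(T+1)}\le\exp\exp(C\Lambda^{22}).
\]
Lemma~\ref{lem:mild}(i) now gives $T_*=\infty$, and \eqref{eq:typeI} is proved.

\smallskip
\noindent\emph{Part (ii).}
Restrict $\omega_0$ to an exhausting sequence of compact subsets of $D$ and mollify. This produces $\omega_0^l\in C_c^\infty(D)$ with $\|\omega_0^l\|_{L^1(D)}\le\Lambda$, converging to $\omega_0$ against every bounded continuous function on $D$. Set $\bu_0^l:=\mathcal B[\omega_0^l]$. For $\bphi\in C_c^\infty(\R^n;\R^n)$, Fubini's theorem gives
\[
  \int_{\R^n}\mathcal B[\omega_0]\cdot\bphi\dd\bx=\int_Dg\dd\omega_0,
  \qquad
  g(\bxi):=\int_{\mathcal O_{\bxi}}\sum_{i,j}J_{ij}\,\partial_j(E*\varphi_i)\dd\sigma_{\bxi},
\]
and the same formula holds for $\omega_0^l$. The function $g$ is continuous. It is also bounded, by \eqref{eq:area} and the estimate $|\nabla E*\bphi|\le C_{\bphi}\langle\bx\rangle^{1-n}$. Hence $\bu_0^l\to\bu_0$ in $\mathscr D'(\R^n)$.

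By part (i), the solutions $\bu^l$ with data $\bu_0^l$ are global and satisfy \eqref{eq:typeI}. Lemma~\ref{lem:mild}(ii) bounds all their derivatives on $[s,\infty)\times\R^n$, uniformly in $l$, for each $s>0$. A subsequence therefore converges in $C^\infty_{\mathrm{loc}}((0,\infty)\times\R^n)$ to a symmetric field $\bu$. The limit satisfies \eqref{eq:typeI}, where the first bound uses Fatou's lemma. By dominated convergence in \eqref{eq:mild}, it is a mild solution on every interval $[s,\infty)$.

It remains to identify the initial value. For $0<t\le1$, the mild formulation gives
\begin{align*}
  \int_{\R^n}\bigl(\bu^l(t)-\bu_0^l\bigr)\cdot\bphi\dd\bx
  &=\int_{\R^n}\bu_0^l\cdot(e^{t\Delta}\bphi-\bphi)\dd\bx\\
  &\quad+\int_0^t\!\!\int_{\R^n}(\bu^l\otimes\bu^l)(s):\nabla e^{(t-s)\Delta}\mathbb P\bphi\dd\bx\dd s .
\end{align*}
The functions $t^{-1}|e^{t\Delta}\bphi-\bphi|$ and $|\nabla e^{(t-s)\Delta}\mathbb P\bphi|$ are bounded by $C_{\bphi}\langle\bx\rangle^{-n-1}$. By \eqref{eq:BSloc} and \eqref{eq:typeI}, the right-hand side is thus at most $C_{\bphi}\Lambda\bigl(t+\mathcal M(\Lambda)\sqrt t\bigr)$ in modulus. Letting $l\to\infty$ and then $t\downarrow0$ shows that $\bu(t)\to\bu_0$ in $\mathscr D'(\R^n)$.
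\end{proof}

\subsection{General data}\label{subsec:general}

We truncate the datum through an antisymmetric potential, as is done for homogeneous fields in \cite{LZZ2026}.

\begin{lemma}\label{lem:split}
Let $\bu_0\in C_0(\R^n)\cap C_b^\infty$ be symmetric and divergence-free, and let $\varepsilon>0$. Then there is a symmetric divergence-free field $\bh_0\in C_c^\infty(\R^n;\R^n)$ with $\|\bu_0-\bh_0\|_\infty\le\varepsilon$.
\end{lemma}

\begin{proof}
The smooth antisymmetric tensor field
\[
  \mathbf A(\bx):=\int_0^1\lambda^{n-2}\bigl(\bu_0(\lambda\bx)\otimes\bx-\bx\otimes\bu_0(\lambda\bx)\bigr)\dd\lambda
\]
satisfies
\[
  \dv\mathbf A(\bx)=\int_0^1\frac{\mathrm d}{\mathrm d\lambda}\bigl(\lambda^{n-1}\bu_0(\lambda\bx)\bigr)\dd\lambda=\bu_0(\bx).
\]
By dominated convergence, $|\mathbf A(\bx)|=o(|\bx|)$ as $|\bx|\to\infty$. Take a radial $\chi\in C_c^\infty(\R^n)$ equal to one on the unit ball, and put $\chi_\ell:=\chi(\cdot/\ell)$ and $\bh_0:=\dv(\chi_\ell\mathbf A)$. This field is symmetric and compactly supported, and it is divergence-free because $\mathbf A$ is antisymmetric. Finally,
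\[
  \bu_0-\bh_0=(1-\chi_\ell)\bu_0-\mathbf A\nabla\chi_\ell
\]
tends to zero uniformly as $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:mild}(ii) and (iii), we may shift the initial time and assume that $\bu_0\in C_0\cap C_b^\infty$. It then suffices to show that the maximal time of existence $T_*$ in $C_0$ is infinite. Suppose that $T_*<\infty$. Constants denoted by $C_*$ may depend on $\bu_0$, on $T_*$, and on the splitting chosen below.

\smallskip
\noindent\emph{Step 1.}
Apply Lemma~\ref{lem:split} with $\varepsilon=(\tau_0/T_*)^{1/2}$. By Lemma~\ref{lem:mild}(i), the datum $\bu_0-\bh_0$ generates a symmetric mild solution $\ba\in C([0,T_*];C_0)$. All spatial derivatives of $\ba$ are bounded on the closed interval $[0,T_*]$.

Set $\bh:=\bu-\ba$ and $\zeta:=\omega_{\bh}$. Subtracting the equations \eqref{eq:vort} for $\bu$ and $\ba$, and using \eqref{eq:div} for $\bh$, we see that \eqref{eq:source} holds with
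\[
  f=-\dv(\bv_{\bh}\,\omega_{\ba})=-\bv_{\bh}\cdot\nabla\omega_{\ba}+(\bb\cdot\bv_{\bh})\,\omega_{\ba}.
\]
By \eqref{eq:vanish}, $|f|\le C_*|\bv_{\bh}|$.

Lemma~\ref{lem:difference} shows that $\bh$ is bounded in every space $W^{m,1}(\R^n)$ on compact subintervals of $[0,T_*)$. The $L^1$ norm of the restriction of such a function to a coordinate two-plane is bounded by its $W^{n-2,1}$ norm, as one sees by integrating once in each remaining variable. Hence $\|\zeta(t)\|_{L^1(D)}$ and $\|f(t)\|_{L^1(D)}$ are locally bounded on $[0,T_*)$. So $(\bu,\bh)$ is admissible on every compact subinterval.

The same lemma gives $\|\bh(t)\|_1\le C_*$ uniformly for $t<T_*$. By \eqref{eq:BSL1},
\[
  \|f(t)\|_{L^1(D)}\le C_*\bigl(1+\Gamma(t)\bigr).
\]
Since $\mathcal L(0,t)\ge0$, Gr\"onwall's inequality provides a number $\Lambda\ge1$ such that
\begin{equation}\label{eq:budget}
  \sup_{0\le t<T_*}\Gamma(t)+\int_0^{T_*}\|f\|_{L^1(D)}\dd t\le\Lambda .
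\end{equation}
In particular, $t\mapsto\mathcal L(0,t)$ is nondecreasing and bounded. As $\mathcal L(s,t)=\mathcal L(0,t)-\mathcal L(0,s)$, we conclude that
\begin{equation}\label{eq:tail}
  \sup_{s\le t<T_*}\mathcal L(s,t)+\int_s^{T_*}\|f\|_{L^1(D)}\dd t\longrightarrow0
  \quad\text{as }s\uparrow T_* .
\end{equation}

\smallskip
\noindent\emph{Step 2.}
Let $T$ and $\delta$ be given by \eqref{eq:parameters} for this $\Lambda$. For large $j$, let $t_j$ be the first time at which $\|\bu(t)\|_\infty$ equals $M_j:=2^j$. By Lemma~\ref{lem:mild}(i) these times exist and increase to $T_*$, and $t_j':=t_j+\tau_0M_j^{-2}<T_*$.

Define $\bu_j$ by \eqref{eq:rescaled}, and define $\ba_j$ and $\bh_j$ in the same way. For large $j$ we have $|\bu_j|\le\frac54$ on $[-T-1,\tau_0]\times\R^n$, and $\|\bu_j(0)\|_\infty=1$. On the same set, $\ba_j$ and its spatial derivatives tend to zero uniformly. By \eqref{eq:C0}, \eqref{eq:budget}, and \eqref{eq:tail}, the pair $(\bu_j,\bh_j)$ therefore satisfies \eqref{eq:normalized} and \eqref{eq:record} on $[-T,\tau_0]$ once $j$ is large. Proposition~\ref{prop:cost} gives
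\[
  \mathcal L(t_j,t_j')\ge\delta\quad\text{for all large }j.
\]
This contradicts \eqref{eq:tail}. Hence $T_*=\infty$, and the remaining assertions follow from Lemma~\ref{lem:mild}.
\end{proof}

\appendix

\section{Standard facts on mild solutions}\label{app:mild}

Let $\mathbb P$ be the Leray projection. The operator $e^{\tau\Delta}\mathbb P\dv$ is convolution with a kernel $\mathcal K_\tau$ satisfying $\|\mathcal K_\tau\|_1\le C\tau^{-1/2}$. A mild solution with divergence-free datum $\bu_0$ is a solution of
\begin{equation}\label{eq:mild}
  \bu(t)=e^{t\Delta}\bu_0-\int_0^t\mathcal K_{t-s}*(\bu\otimes\bu)(s)\dd s .
\end{equation}
For data in $L^n$ we mean the solution constructed by Kato \cite{Kato1984}.

\begin{lemma}\label{lem:mild}
There is a constant $\tau_0=\tau_0(n)\in(0,1)$ for which the following statements hold.
\begin{enumerate}
\item[\textup{(i)}]
A divergence-free $\bu_0\in C_0(\R^n)$ with $\|\bu_0\|_\infty\le M$ generates a unique mild solution $\bu\in C([0,\tau_0M^{-2}];C_0)$, and $|\bu|\le\frac54M$. If the maximal time of existence $T_*$ is finite, then $\|\bu(t)\|_\infty\to\infty$ as $t\uparrow T_*$. If $\bu_0\in C_b^\infty$, then $\bu$ is smooth up to $t=0$, and its derivatives are bounded on $[0,t]\times\R^n$ for each $t<T_*$.

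\item[\textup{(ii)}]
Bounded mild solutions are smooth for positive times and solve \eqref{eq:NS} classically. If $|\bu|\le M$ on $[t-\tau,t]\times\R^n$ with $0<\tau\le M^{-2}$, then
\[
  \|\partial_t^l\nabla^m\bu(t)\|_\infty\le C_{l,m}\,M\,\tau^{-l-m/2},\qquad l,m\ge0.
\]

\item[\textup{(iii)}]
A divergence-free $\bu_0\in L^q(\R^n)$ with $n\le q<\infty$ generates a local mild solution. It is continuous with values in $L^q$, and for positive times also with values in $C_0$. It remains continuous in $L^q$ as long as it can be continued in $C_0$.
\end{enumerate}
In all cases the solution is symmetric if the datum is.
\end{lemma}

\begin{proof}
Part (i) follows from the contraction principle applied to \eqref{eq:mild}; see \cite{GIM1999}. Part (ii) is \cite[Proposition~4.1]{KNSS2009}. The local assertions of (iii) are proved in \cite{Giga1986,Kato1984}. Once $\bu$ is bounded, \eqref{eq:mild} can be read as a linear Volterra equation with a bounded coefficient and an integrable kernel. Such an equation is uniquely solvable both in $L^\infty$ and in $L^q\cap L^\infty$, which gives the last assertion of (iii). Symmetry follows from uniqueness, since \eqref{eq:mild} is invariant under $O(n)$.
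\end{proof}

\begin{lemma}\label{lem:difference}
Let $\bu$ and $\ba$ be mild solutions on $[0,t_1]$ that are bounded together with all their spatial derivatives. Suppose that $\bh:=\bu-\ba$ has initial value $\bh_0\in C_c^\infty(\R^n;\R^n)$. Then $\bh\in L^\infty(0,t_1;W^{m,1}(\R^n))$ for every $m$. Moreover, $\sup_{0\le t\le t_1}\|\bh(t)\|_1$ is bounded in terms of $n$, $\bh_0$, and upper bounds for $t_1$ and $\sup_t\|\ba(t)\|_{W^{1,\infty}}$ alone.
\end{lemma}

\begin{proof}
The difference solves the linear Volterra equation
\begin{equation}\label{eq:Volterra}
  \bh(t)=e^{t\Delta}\bh_0-\int_0^t\mathcal K_{t-s}*(\bu\otimes\bh+\bh\otimes\ba)(s)\dd s .
\end{equation}
This equation is uniquely solvable both in $L^\infty$ and in $W^{m,1}\cap L^\infty$, which proves the first assertion. In particular $\bh$ is bounded in every space $H^m$, so we may pair the equation
\[
  \partial_t\bh-\Delta\bh+\mathbb P\bigl((\bu\cdot\nabla)\bh+(\bh\cdot\nabla)\ba\bigr)=\boldsymbol 0
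\]
with $\bh$. The result is
\[
  \|\bh(t)\|_2\le\|\bh_0\|_2\exp\Bigl(\int_0^t\|\nabla\ba\|_\infty\dd s\Bigr).
\]
Writing $\bu\otimes\bh=\bh\otimes\bh+\ba\otimes\bh$ in \eqref{eq:Volterra}, we then obtain
\[
  \|\bh(t)\|_1\le\|\bh_0\|_1
  +C\int_0^t\frac{\|\bh(s)\|_2^2+\|\ba(s)\|_\infty\|\bh(s)\|_1}{\sqrt{t-s}}\dd s .
\]
The singular Gr\"onwall inequality gives the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Calderon1990}
C.~P. Calder\'on, \emph{Existence of weak solutions for the Navier--Stokes equations with initial data in $L^p$}, Trans. Amer. Math. Soc. \textbf{318} (1990), 179--200.

\bibitem{CSTY2009}
C.-C. Chen, R.~M. Strain, T.-P. Tsai, and H.-T. Yau, \emph{Lower bounds on the blow-up rate of the axisymmetric Navier--Stokes equations II}, Comm. Partial Differential Equations \textbf{34} (2009), 203--232.

\bibitem{CJL2022}
K. Choi, I.-J. Jeong, and D. Lim, \emph{Global regularity for some axisymmetric Euler flows in $\R^d$}, arXiv:2212.11461.

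\bibitem{DrivasElgindi2023}
T.~D. Drivas and T.~M. Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, EMS Surv. Math. Sci. \textbf{10} (2023), 1--100.

\bibitem{Elgindi2021}
T.~M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. (2) \textbf{194} (2021), 647--727.

\bibitem{FengSverak2015}
H. Feng and V. \v Sver\'ak, \emph{On the Cauchy problem for axi-symmetric vortex rings}, Arch. Ration. Mech. Anal. \textbf{215} (2015), 89--123.

\bibitem{FR1994}
J. Frehse and M. R\r u\v zi\v cka, \emph{On the regularity of the stationary Navier--Stokes equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{21} (1994), 63--95.

\bibitem{GallaySverak2015}
Th. Gallay and V. \v Sver\'ak, \emph{Remarks on the Cauchy problem for the axisymmetric Navier--Stokes equations}, Confluentes Math. \textbf{7} (2015), 67--92.

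\bibitem{George2026}
R.~J. George, C. Yang, P. Song, T.~Y. Hou, and A. Anandkumar, \emph{Formalizing Leray--Hopf nonuniqueness for the unforced Navier--Stokes equations}, arXiv:2612.04720.

\bibitem{Giga1986}
Y. Giga, \emph{Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier--Stokes system}, J. Differential Equations \textbf{62} (1986), 186--212.

\bibitem{GIM1999}
Y. Giga, K. Inui, and S. Matsui, \emph{On the Cauchy problem for the Navier--Stokes equations with nondecaying initial data}, Quad. Mat. \textbf{4} (1999), 27--68.

\bibitem{GMT2023}
S. Gustafson, E. Miller, and T.-P. Tsai, \emph{Growth rates for anti-parallel vortex tube Euler flows in three and higher dimensions}, arXiv:2303.12043.

\bibitem{JiaSverak2014}
H. Jia and V. \v Sver\'ak, \emph{Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions}, Invent. Math. \textbf{196} (2014), 233--265.

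\bibitem{Kato1984}
T. Kato, \emph{Strong $L^p$-solutions of the Navier--Stokes equation in $\R^m$, with applications to weak solutions}, Math. Z. \textbf{187} (1984), 471--480.

\bibitem{KNSS2009}
G. Koch, N. Nadirashvili, G. Seregin, and V. \v Sver\'ak, \emph{Liouville theorems for the Navier--Stokes equations and applications}, Acta Math. \textbf{203} (2009), 83--105.

\bibitem{KochTataru2001}
H. Koch and D. Tataru, \emph{Well-posedness for the Navier--Stokes equations}, Adv. Math. \textbf{157} (2001), 22--35.

\bibitem{Lady1968}
O.~A. Ladyzhenskaya, \emph{Unique solvability in the large of the three-dimensional Cauchy problem for the Navier--Stokes equations in the presence of axial symmetry}, Zap. Nauchn. Sem. LOMI \textbf{7} (1968), 155--177.

\bibitem{LZZ2026}
B. Lai, R. Zhang, and X. Zheng, \emph{Smooth forward self-similar solutions of the incompressible Navier--Stokes equations in high dimensions}, arXiv:2611.22463.

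\bibitem{LeiRen2026}
Z. Lei and X. Ren, \emph{A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing}, arXiv:2611.41379.

\bibitem{LeiZhang2011}
Z. Lei and Q.~S. Zhang, \emph{A Liouville theorem for the axially-symmetric Navier--Stokes equations}, J. Funct. Anal. \textbf{261} (2011), 2323--2345.

\bibitem{LMNP1999}
S. Leonardi, J. M\'alek, J. Ne\v cas, and M. Pokorn\'y, \emph{On axially symmetric flows in $\R^3$}, Z. Anal. Anwendungen \textbf{18} (1999), 639--649.

\bibitem{LiYang2022}
Y.~Y. Li and Z. Yang, \emph{Regular solutions of the stationary Navier--Stokes equations on high dimensional Euclidean space}, Comm. Math. Phys. \textbf{394} (2022), 711--734.

\bibitem{MillerTsai2022}
E. Miller and T.-P. Tsai, \emph{On the regularity of axisymmetric, swirl-free solutions of the Euler equation in four and higher dimensions}, arXiv:2204.13406.

\bibitem{Nash1958}
J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.

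\bibitem{OpenAI2026}
OpenAI, \emph{Finite time blowup for Navier--Stokes}, preprint, 2026.

\bibitem{Struwe1995}
M. Struwe, \emph{Regular solutions of the stationary Navier--Stokes equations on $\R^5$}, Math. Ann. \textbf{302} (1995), 719--741.

\bibitem{Tao2021}
T. Tao, \emph{Quantitative bounds for critically bounded solutions to the Navier--Stokes equations}, Proc. Sympos. Pure Math. \textbf{104}, Amer. Math. Soc., 2021, 149--193.

\bibitem{UY1968}
M.~R. Ukhovskii and V.~I. Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech. \textbf{32} (1968), 52--61.

\bibitem{WangYang2026}
W. Wang and G. Yang, \emph{Regular solutions of the stationary Navier--Stokes equations in arbitrarily high dimensions}, arXiv:2609.24206.

\end{thebibliography}

\end{document}
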